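\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rn}{{\mathbb R^n}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\Sq}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RE}{Re}

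\begin{document}

\title[The Kato problem for complex operators in non-divergence form]{The Kato problem for operators in non-divergence form with complex coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the Kato square root problem in $L^2_w$, $w\in A_2$, for systems $L=-\sum a_{ij}D_iD_j$ with bounded measurable complex coefficients: if $L$ is sectorial, then $\|\sqrt Lu\|\approx\|\nabla u\|$ holds if and only if $\|\nabla u\|^2\lesssim\|u\|\,\|Lu\|$. We also show, in every $L^p_w$, that a differential system of any order which is sectorial on its natural Sobolev domain has a bounded $H^\infty$ calculus and satisfies the square root estimate. If it generates an analytic semigroup, it has maximal regularity. We assume no regularity of the coefficients, no accretivity and no $R$-boundedness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

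Kato's conjecture for complex elliptic operators in divergence form was proved on the line in \cite{CMcM} and in all dimensions in \cite{AHLMcT}. The method has since reached systems of higher order \cite{AHMcT}, first order systems \cite{AKMc,AAMc}, degenerate operators \cite{CUR} and parabolic operators \cite{AEN}. In all of this work the coefficients are accretive, and Hilbert space arguments supply the resolvent bounds from which the harmonic analysis starts.

Much less is known about operators in non-divergence form,
\begin{equation}\label{Ldef}
Lu=-\sum_{i,j=1}^n a_{ij}D_iD_ju .
\end{equation}
Kenig and Meyer \cite{KM} treated complex coefficients for $n=1$. For $n\ge2$, a bounded $H^\infty$ calculus, and with it the domain of the square root, was obtained by perturbation from constant coefficients, for uniformly continuous coefficients \cite{AHS,DS} and for coefficients of small BMO norm \cite{DY}. Escauriaza, Hidalgo-Palencia and Hofmann \cite{EHH} went beyond perturbation. For real smooth coefficients, they proved $\|\sqrt Lu\|_{L^2_W}\approx\|\nabla u\|_{L^2_W}$, with constants independent of the smoothness, provided that the positive solution $W$ of $L^*W=0$ is an $A_2$ weight. Song and Zhang \cite{SZ} deduced Riesz transform bounds below $L^2$. These proofs rest on the positivity of $W$ and on Gaussian bounds, and \cite{EHH} leaves the complex case open.

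For complex coefficients one cannot expect a theorem under ellipticity alone. We shall see that an elliptic $L$ may have a negative eigenvalue, in all weighted spaces at once. The meaningful question is whether the square root satisfies Kato's estimate when $L$ is sectorial, so that $\sqrt L$ is defined. We answer it.

Let $A=(a_{ij})$, where the $a_{ij}$ are bounded measurable functions on $\Rn$ with values in the complex $N\times N$ matrices. Recall that a weight $w$ is in $A_p$, $1<p<\infty$, if
\[
[w]_{A_p}:=\sup_B\Big(\fint_Bw\Big)\Big(\fint_Bw^{1-p'}\Big)^{p-1}<\infty ,
\]
the supremum being over balls. We write $L^p_w=L^p(\Rn,w\,dx;\mathbb C^N)$, and $H^1_w,H^2_w$ for the Sobolev spaces built on $L^2_w$. We call $L$ \emph{sectorial in $L^2_w$} if the operator \eqref{Ldef} with domain $H^2_w$ has a closure $\LL$ such that $1+t^2\LL$ is invertible and $\|(1+t^2\LL)^{-1}\|\le M$ for all $t>0$.

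\begin{theorem}\label{th:A}
Let $w\in A_2$, and let $L$ be sectorial in $L^2_w$. The following are equivalent.
\begin{enumerate}
\item[(i)] The domain of $\sqrt\LL$ is $H^1_w$, and $\|\sqrt\LL u\|_{L^2_w}\approx\|\nabla u\|_{L^2_w}$.
\item[(ii)] There is $M'$ such that $\|\nabla u\|_{L^2_w}^2\le M'\|u\|_{L^2_w}\|Lu\|_{L^2_w}$ for all $u\in H^2_w$.
\end{enumerate}
If they hold, then $\LL$ has a bounded $H^\infty$ calculus, and the constants in {\rm(i)} depend only on $n$, $N$, $\|A\|_\infty$, $[w]_{A_2}$, $M$ and $M'$.
\end{theorem}

No estimate for $\nabla^2u$ is assumed here. When derivatives of top order are controlled, we can treat every exponent, every order and every form of the operator. To include parabolic operators, we give the variable $x_j$ a positive integer weight $\kappa_j$, and set
\[
\av\alpha=\sum_j\kappa_j\alpha_j,\qquad \rho(x)=\max_j|x_j|^{1/\kappa_j}.
\]
Balls and $A_p$ weights then refer to the metric $\rho(x-y)$. The elliptic case is $\kappa_j=1$ for all $j$. Let $k,l\ge0$ be integers divisible by each $\kappa_j$, with $m=k+l>0$. Put $\DD_ku=(D^\alpha u)_{\av\alpha\le k}$, and consider
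\begin{equation}\label{Lgen}
L=\DD_l^*A\,\DD_k=\sum_{\av\beta\le l,\ \av\alpha\le k}(-D)^\beta A_{\beta\alpha}D^\alpha ,\qquad A_{\beta\alpha}\in L^\infty(\Rn;\mathbb C^{N\times N}).
\end{equation}
The cases $l=0$, $k=l$ and $k=0$ are the non-divergence, divergence and double divergence forms. Let $\Lambda$ be the Fourier multiplier $(1+\sum_j\xi_j^{2m/\kappa_j})^{1/2m}$, and let $H^s=H^{s,p}_w=\Lambda^{-s}L^p_w$. Finally, let $\Sigma_\vartheta=\{z\ne0:|\arg z|<\vartheta\}$.

\begin{theorem}\label{th:B}
Let $1<p<\infty$, $w\in A_p$ and $0<\vartheta<\nu<\pi$. Suppose that $L$ is given by \eqref{Lgen}, and that $L-\zeta:H^k\to H^{-l}$ is invertible, with
\begin{equation}\label{hyp}
\|(L-\zeta)^{-1}\|_{H^{-l}\to H^k}\le M\qquad\text{for all }\zeta\in\mathbb C\setminus\Sigma_\vartheta .
\end{equation}
Regard $L$ as an operator in $H^{-l}$ with domain $H^k$. Then:
\begin{enumerate}
\item[(i)] $\|\phi(L)\|\le C\sup_{\Sigma_\nu}|\phi|$ for all bounded holomorphic $\phi$ on $\Sigma_\nu$. The constant depends only on $n,N,\kappa,k,l,p,[w]_{A_p},\|A\|_\infty,M,\vartheta,\nu$.
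\item[(ii)] $L^a:H^{s+am}\to H^s$ is an isomorphism for $-l\le s\le s+am\le k$. In particular, if $l\le k$, then $\|\sqrt Lu\|_{L^p_w}\approx\|u\|_{H^{m/2}}$.
\item[(iii)] If $\vartheta<\pi/2$, then $L$ has maximal regularity: for $1<r<\infty$ and $f\in L^r(0,\infty;H^{-l})$, the solution of $u'+Lu=f$, $u(0)=0$, lies in $L^r(0,\infty;H^k)$.
\end{enumerate}
\end{theorem}

Hypothesis \eqref{hyp} says exactly that $L$, with domain $H^k$, is invertible and sectorial. By a Neumann series, it holds for some $\vartheta<\pi$ once it holds for $\zeta\le0$. The two theorems have unconditional consequences, of which we record the following. Here $N=1$, and $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{theorem}\label{th:C}
Let $L$ be given by \eqref{Ldef}.
\begin{enumerate}
\item[(a)] If $A$ is complex and measurable and satisfies the Cordes-type condition $|A-I|\le\gamma<1$, then $\|\sqrt Lu\|_{L^2}\approx\|\nabla u\|_{L^2}$. If $A$ also depends measurably on a time variable $\tau$, then in $L^2(\mathbb R^{n+1})$
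\[
\|\sqrt{\partial_\tau+L}\,u\|\approx\|\nabla_xu\|+\||\partial_\tau|^{1/2}u\| .
\]
\item[(b)] The constant $1$ is sharp. For $n\ge2$ and $\gamma>1$ there is a complex $A$, with $|A-I|\le\gamma$ and $\RE A\xi\cdot\bar\xi\ge|\xi|^2/3$, for which $L$ has a negative eigenvalue. The eigenfunction lies in $H^{2,p}_w$ for all $p$ and all $w\in A_p$.
\item[(c)] If $n=2$, then $\|\sqrt Lu\|_{L^2}\approx\|\nabla u\|_{L^2}$ for every real, symmetric, measurable, uniformly elliptic $A$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the setting of \cite{EHH}, $L$ is m-accretive in $L^2_W$, and (ii) of Theorem \ref{th:A} follows from the identity $\RE\int Lu\,\bar u\,W=\int A\nabla u\cdot\nabla\bar u\,W$. So Theorem \ref{th:A} contains their estimate for $L$. We do not revisit their estimate for the normalized adjoint. Gradient bounds are a real restriction even for real coefficients: ellipticity gives no unweighted $W^{1,1}$ estimate when $n\ge3$ \cite{LST}.
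\end{remark}

\begin{remark}
Brezis asked whether every analytic semigroup on $L^p$ has maximal regularity. Kalton and Lancien \cite{KL} showed that the answer is no for $p\ne2$, and Weis \cite{We} identified the missing condition as $R$-boundedness of the resolvent. Sectorial operators without a bounded calculus exist in Hilbert space \cite{McY} and among pseudodifferential operators \cite{Hi}; see also the survey \cite{F}. Theorem \ref{th:B} shows that neither phenomenon occurs for the differential operators \eqref{Lgen} on their natural domains.

The closest earlier result is that of Hyt\"onen, McIntosh and Portal \cite{HMcP}. They obtain the calculus for perturbed Dirac operators in $L^p$, assuming $R$-boundedness. For rough coefficients, that assumption is usually checked by means of an $L^2$ theory \cite{BK}, which need not exist here. We derive it from \eqref{hyp} at a single exponent. Up to a shift of $L$, \eqref{hyp} is the conclusion of the usual Sobolev solvability theorems, such as those of \cite{KK,DK} for coefficients that are merely measurable in one variable. Each of those theorems now yields a bounded calculus and a square root estimate.
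\end{remark}

\begin{remark}
For $k=l$, $p=2$ and $w=1$, the Lax--Milgram lemma gives \eqref{hyp} for accretive $A$, and one recovers the theorems of \cite{AHLMcT,AHMcT}. This is not a new proof of them, since our $T(b)$ step is theirs. We work on the whole space only, and we do not know whether Theorem \ref{th:A} holds for $p\ne2$.
\end{remark}

Here is the plan of the paper.
\begin{itemize}
\item Section \ref{s2} collects known tools, among them a local $T(b)$ lemma for smooth kernels.
\item Section \ref{s3} proves Theorem \ref{th:A}. The main difficulty is the quadratic estimate for $\LL$, whose resolvent kernel has no regularity in the second variable. We obtain it by estimating increments over many scales in two ways. A hole-filling argument in the scale parameter then gives the square root estimate.
\item Section \ref{s4} proves Theorem \ref{th:B}. The new step is the $R$-boundedness of the resolvent.
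\item Section \ref{s5} proves Theorem \ref{th:C}.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item The constants $C,c$, and those implicit in $\lesssim$ and $\approx$, depend only on the parameters in the theorem being proved. Subscripts show further dependence.
\item We write $t\cdot x=(t^{\kappa_j}x_j)_j$, $B_t(x)=\{y:\rho(x-y)<t\}$ and $d=\sum\kappa_j$.
\item Sums and sequences indexed by $s$ or $t$ run over $2^\Z$. Also $\delta\in2^\Z$, $\delta\le1$.
\item The dyadic cubes of side $\ell(Q)=t$ are $Q=t\cdot(z+[0,1)^n)$, $z\in\Z^n$. The operator $E_t$ takes Lebesgue averages over them.
\item We set $\av f_{q,B}=(w(B)^{-1}\int_B|f|^qw)^{1/q}$ and $\MM_qf(x)=\sup_{t>0}\av f_{q,B_t(x)}$.
\item $S^*$ is the adjoint for the unweighted pairing. If $S$ acts on $L^p_w$, then $S^*$ acts on $L^{p'}_\sigma$, where $\sigma=w^{1-p'}\in A_{p'}$.
\item For a sequence $(f_i)$ we write $\tn{f_i}=\|(\sum_i|f_i|^2)^{1/2}\|_{L^p_w}$ and $\tn{f_i}_s=\tn{\Lambda^sf_i}$. A family of operators is \emph{$\ell^2$-bounded} if $\tn{S_if_i}\lesssim\tn{f_i}$ for all finite choices of $S_i$ from the family. On $L^p_w$ this is the same as $R$-boundedness.
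\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Weighted Littlewood--Paley theory}
The following facts are classical in the isotropic case. Their proofs apply equally to the space of homogeneous type $(\Rn,\rho,dx)$; see \cite{St,GR}.

\begin{lemma}\label{lem:std}
Let $1<p<\infty$ and $w\in A_p$.
\begin{enumerate}
\item[(i)] The weight $w$ is doubling, $w(E)\lesssim(|E|/|B|)^cw(B)$ for $E\subset B$, and $w\in A_{p/r}$ for some $r\in(1,2]$. In particular $(\fint_B|f|^r)^{1/r}\lesssim\av f_{p,B}$.
\item[(ii)] {\rm(Fefferman--Stein)} If $q<\min(p,2)$, then $\tn{\MM_qf_i}\lesssim\tn{f_i}$.
\item[(iii)] {\rm(Marcinkiewicz--Zygmund)} A single bounded operator on $L^p_w$ is $\ell^2$-bounded.
\item[(iv)] {\rm(Mikhlin, Rubio de Francia)} A family of Fourier multipliers whose symbols satisfy $|\partial^\alpha a(\xi)|\le C_\alpha\rho(\xi)^{-\av\alpha}$ uniformly is $\ell^2$-bounded on $L^p_w$.
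\end{enumerate}
\end{lemma}

By (iv), the spaces $H^s$ form a complex interpolation scale, and $\|\DD_ju\|_{L^p_w}\approx\|u\|_{H^j}$ for $j=k,l,m$. Also, $\DD_l^*:L^p_w\to H^{-l}$ has a bounded right inverse, given by a Fourier multiplier.

Fix a real even $\widehat\varphi\in C_c^\infty$ that equals $1$ near the origin. Let $P_tf=\varphi_t*f$ be the multiplier $\widehat\varphi(t\cdot\xi)$, and put
\[
V_t=t^{-m}\Lambda^{-m}(I-P_t),\qquad 0<t\le1 .
\]
In the isotropic case we also write $I-P_t=t\,\vec V_t\cdot\nabla$, where $\vec V_t$ has symbol $-i\xi(1-\widehat\varphi(t\xi))/(t|\xi|^2)$. The families $P_t$, $V_t$ and $\vec V_t$ are $\ell^2$-bounded by (iv). Applying (iv) to dyadic sums with random signs gives
\begin{equation}\label{LP}
\tn{(V_tf)_{t\le1}}\lesssim\|f\|_{L^p_w},\qquad \tn{\vec V_tf}\lesssim\|f\|_{L^p_w}.
\end{equation}

\subsection{Off-diagonal estimates}

\begin{definition}
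Let $1<q\le p$ and $w\in A_q$. A bounded operator $S$ on $L^p_w$ is \emph{$q$-local at scale $t$} if
\[
\|SF\|_{L^q_w(Q)}\le Ce^{-c\dist(Q,Q')/t}\|F\|_{L^q_w}
\]
whenever $Q,Q'$ are dyadic cubes with side in $(t/2,t]$ and $F\in L^p_w$ is supported in $Q'$.
\end{definition}

This property is preserved by sums, products, multiplication by bounded functions, and passage to a comparable scale.

\begin{lemma}\label{lem:local}
Let $S$ be $q$-local at scale $t$.
\begin{enumerate}
\item[(i)] We have $|P_{\delta t}SF|\le C_\delta\MM_qF$. If $t\in2^\Z$, the same bound holds for $E_{\delta t}SF$.
\item[(ii)] For every $K$, the kernel of $\theta_t=P_{\delta t}SP_{\delta t}$ satisfies
\begin{equation}\label{kernel}
|\theta_t(x,y)|+\sum_jt^{\kappa_j}\big(|\partial_{x_j}\theta_t(x,y)|+|\partial_{y_j}\theta_t(x,y)|\big)\le C_K\,t^{-d}\Big(1+\frac{\rho(x-y)}t\Big)^{-K},
\end{equation}
with $C_K$ depending also on $\delta$.
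\end{enumerate}
\end{lemma}

\begin{proof}
Split $F$ along cubes. Since $w\in A_q$ is doubling,
\begin{equation}\label{annuli}
\fint_{B_t(z)}|SF|\lesssim\sum_{j\ge0}e^{-c2^j}\av F_{q,B_{2^jt}(z)} .
\end{equation}
The right side is at most $\MM_qF(x)$ times a fixed power of $2+\rho(x-z)/t$. The rapid decay of $\varphi$ now gives (i). If $F=\varphi_{\delta t}(\cdot-y)e$ with $|e|=1$, then the right side of \eqref{annuli} is at most $C_{K,\delta}\,t^{-d}(1+\rho(z-y)/t)^{-K}$. Convolution with $\varphi_{\delta t}$ gives the bound for $\theta_t(x,y)e$. Derivatives fall on one of the two copies of $\varphi$, and are treated in the same way.
\end{proof}

\subsection{Functions of a sectorial operator}
We refer to \cite{Mc,Ha} for the holomorphic functional calculus. Set
\[
\mu(z)=\min(|z|,|z|^{-1}),\qquad \psi(z)=\frac z{(z+1)(z+2)(z+3)},\qquad h(z)=1-\big(1-(1+z)^{-5}\big)^3 ,
\]
and define $\psi_1$ by
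\begin{equation}\label{telescope}
h(z)-h(2^mz)=\psi(z)^2\psi_1(z).
\end{equation}
The rational functions $\psi$, $z\psi$ and $\psi_1$ are $O(\mu)$ on each $\Sigma_\nu$, and $\sum_t(\psi^2\psi_1)(t^mz)=1$ there. For a sectorial operator $T$ we write
\[
\Psi_t=\psi(t^mT),\qquad \Psi_t'=t^mT\Psi_t .
\]

\begin{lemma}\label{lem:fc}
Let $T$ be an injective sectorial operator in $L^p_w$. Suppose that the operators $\zeta(\zeta-T)^{-1}$, $0\ne\zeta\notin\Sigma_\vartheta$, form an $\ell^2$-bounded family. Let $\vartheta<\nu<\pi$.
\begin{enumerate}
\item[(i)] The operators $\phi(T)$, with $\phi$ holomorphic and $|\phi(z)|\le\mu(az)^{1/2}$ on $\Sigma_\nu$ for some $a>0$, form an $\ell^2$-bounded family. Moreover $\|\Psi_t\Psi_s\|\lesssim\mu(t/s)^{m/2}$.
\item[(ii)] $\tn{\Psi'_tf}\lesssim\tn{\Psi_tf}$.
\item[(iii)] If the quadratic estimate $\tn{\Psi_tf}\lesssim\|f\|$ holds for $T$ in $L^p_w$ and for $T^*$ in $L^{p'}_\sigma$, then $T$ has a bounded $H^\infty(\Sigma_\nu)$ calculus.
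\end{enumerate}
\end{lemma}

For $p=2$, $\ell^2$-boundedness is just uniform boundedness. The lemma also applies in $H^s$, which is isometric to $L^p_w$.

\begin{proof}
For (i), write $\phi(T)$ as a Cauchy integral over $\partial\Sigma_\vartheta$, substitute $\zeta=z/a$, and use Minkowski's inequality. The last assertion of (i) follows from
\begin{equation}\label{mu}
\mu(t^mz)\mu(s^mz)\le\mu(t/s)^{m/2}\mu(s^mz)^{1/2}.
\end{equation}
For (ii), write $\Psi'_tf=\sum_s[\Psi'_t(\psi\psi_1)(s^mT)]\Psi_sf$. By (i) and \eqref{mu}, the terms with $s=2^jt$ contribute at most $C2^{-|j|m/2}\tn{\Psi_sf}$. For (iii), let $\phi$ have power decay at $0$ and $\infty$. Then
\[
\int\phi(T)f\cdot\bar g=\sum_t\int\phi(T)\psi_1(t^mT)\Psi_tf\cdot\overline{\Psi_t^*g}.
\]
By (i) and H\"older's inequality this is at most $C\sup|\phi|\,\|f\|\,\|g\|$. McIntosh's convergence lemma removes the decay assumption.
\end{proof}

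\subsection{A local $T(b)$ lemma}
The next lemma is a version of the stopping time argument of \cite{AHLMcT}, with testing conditions below $L^2$ as in \cite{Ho,GH}. We include the proof for completeness.

\begin{lemma}\label{lem:Tb}
Let $\mathcal T$ be $2^\Z$ or $2^\Z\cap(0,1]$, let $w\in A_p$, and let $\theta_t$, $t\in\mathcal T$, have matrix kernels satisfying \eqref{kernel}. Suppose that for each dyadic $Q$ with $\ell(Q)\in\mathcal T$ and each unit vector $e$ there is a function $b$ such that
\begin{equation}\label{testing}
\|b\|_{L^p_w}+\tn{(\theta_tb)_{t\le\ell(Q)}}\lesssim w(Q)^{1/p},\qquad \Big|\fint_Qb-e\Big|\le\frac14 .
\end{equation}
Then $\tn{(\theta_tF)_{t\in\mathcal T}}\lesssim\|F\|_{L^p_w}$.
\end{lemma}

\begin{proof}
Let $\gamma_t(x)=\int\theta_t(x,y)\,dy$, and let $|\gamma_t|$ be its operator norm. By the $T1$ theorem for square functions \cite{CJ} and vector-valued Calder\'on--Zygmund theory, it suffices to prove
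\begin{equation}\label{carleson}
\sup_Q\fint_Q\sum_{t\le\ell(Q)}|\gamma_t|^2\lesssim1 .
\end{equation}
For a small $\eta$ and a unit vector $e$, put $g_t=(|\gamma_te|-(1-\eta)|\gamma_t|)_+$. The sum of the $g_t$ over an $\eta/2$-net of vectors $e$ is at least $\eta|\gamma_t|/2$. So it is enough to prove \eqref{carleson} for $g_t$, with $e$ fixed.

Fix $Q$ and the corresponding $b$, and take $r$ from Lemma \ref{lem:std}(i). Let $b'=b1_{B_{2\ell(Q)}(x_Q)}$, where $x_Q\in Q$. On $Q$ we have, for $t\le\ell(Q)$,
\[
\gamma_tE_tb=\theta_tb-\theta_t(b-b')-(\theta_t-\gamma_tP_t)b'-\gamma_t(P_t-E_t)b' .
\]
The second term is $O(t/\ell(Q))$, because $|b|$ has bounded averages over all balls containing $Q$. The square functions of $\theta_t-\gamma_tP_t$ and of $P_t-E_t$ are bounded on unweighted $L^r$, by the $T1$ theorem and by \cite[Section 3]{JSW} respectively. Since $\int|b'|^r\lesssim|Q|$, we obtain
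\begin{equation}\label{Lr}
\fint_Q\Big(\sum_{t\le\ell(Q)}|\gamma_tE_tb|^2\Big)^{r/2}\lesssim1 .
\end{equation}

Select the maximal dyadic $R\subset Q$ for which $\RE\fint_Rb\cdot\bar e<1/2$ or $\fint_R|b|>K$. Let $U$ be the union of those satisfying the first condition. Then
\[
\tfrac34|Q|\le\tfrac12|Q|+\int_{Q\setminus U}|b|\le\tfrac12|Q|+C|Q|^{1/r}|Q\setminus U|^{1/r'} ,
\]
so $|Q\setminus U|\ge3\beta|Q|$ with $\beta>0$ independent of $K$. For large $K$ the other selected cubes have total measure at most $\beta|Q|$.

Let $x\in Q$ lie in no selected cube, let $t\le\ell(Q)$, and suppose $g_t(x)>0$. Put $\Gamma=\gamma_t(x)/|\gamma_t(x)|$ and $v=E_tb(x)$. Then $|\Gamma^*\Gamma e-e|\le\sqrt{2\eta}$, so
\[
|\Gamma v|\ge\RE\,(\Gamma v\cdot\overline{\Gamma e})\ge\tfrac12-K\sqrt{2\eta}\ge\tfrac14
\]
if $\eta$ is small. Thus $g_t(x)\le4|\gamma_tE_tb(x)|$. By \eqref{Lr}, the function $G_Q=(\sum_{t\le\ell(Q)}g_t^2)^{1/2}$ is at most a constant $K'$ on a subset of $Q$ of measure at least $\beta|Q|$.

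We finish with the John--Nirenberg argument of \cite{AHLT}. Discard all $t$ below some $t_0>0$ and above some $t_1$, so that $G_Q$ is continuous and $X=\sup_Q\fint_QG_Q^2$ is finite. Write $Q\cap\{G_Q>K'\}$ as a union of maximal dyadic cubes $R$. The parent of $R$ contains a point where $G_Q\le K'$, and $|g_t(x)-g_t(y)|\lesssim\rho(x-y)/t$. Hence $G_Q^2\le C+G_R^2$ on $R$. It follows that $X\le C+(1-\beta)X$, uniformly in the truncation.
\end{proof}

\section{The Kato problem in $L^2_w$}\label{s3}

This section proves Theorem \ref{th:A}. The geometry is isotropic, $m=p=2$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2_w$. We write $\widetilde S=w^{-1}S^*w$ for the adjoint in $L^2_w$, and put $R_t=(1+t^2\LL)^{-1}$, $\Psi_t=\psi(t^2\LL)$.

That (i) implies (ii) follows from the moment inequality $\|\sqrt\LL u\|^2\lesssim\|u\|\,\|\LL u\|$. From now on we assume (ii). Passing to the closure, we find that $D(\LL)\subset H^1_w$ and
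\begin{equation}\label{grad}
\|\nabla u\|\lesssim t^{-1}\|u\|+t\|\LL u\|,\qquad u\in D(\LL),\ t>0 .
\end{equation}
In particular $\LL$ is injective, and $t\nabla R_t$ and $t\nabla\Psi_t$ are uniformly bounded. Most of the work goes into the following result.

\begin{theorem}\label{th:quad}
We have $\sum_t\|\Psi_tf\|^2+\sum_t\|\widetilde\Psi_tf\|^2\lesssim\|f\|^2$.
\end{theorem}

\subsection{Reduction to quadratic estimates}
Consider the seminorms
\[
\KK(t,u)=\inf_{v\in H^2_w}\big(t^{-1}\|u-v\|+t\|\nabla^2v\|\big).
\]
They are continuous in $t$, and comparable for comparable $t$. Weighted Littlewood--Paley theory gives the standard equivalence
\begin{equation}\label{Kfun}
\sum_t\KK(t,u)^2\approx\int_0^\infty\KK(t,u)^2\,\frac{dt}t\approx\|\nabla u\|^2,\qquad u\in H^1_w .
\end{equation}
The next lemma says that \eqref{grad} improves itself: functions in $D(\LL)$ have more than one derivative.

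\begin{lemma}\label{lem:gain}
There is $a\in(0,1]$ such that, for $u\in D(\LL)$ and $s,t>0$,
\[
\KK(s,u)\lesssim\mu(s/t)^{a/2}\big(t^{-1}\|u\|+t\|\LL u\|\big).
\]
\end{lemma}

\begin{proof}
For $s\ge t$, use $\KK(s,u)\le\|u\|/s$. For $s<t$, set $\Phi(t)=\int_0^t\KK(s,u)^2\,ds/s$. Let $v\in H^2_w$. Since $\KK(s,u)\le\KK(s,u-v)+s\|\nabla^2v\|$, we may apply \eqref{Kfun} and then \eqref{grad} to $u-v$, and obtain
\[
\Phi(t)^{1/2}\lesssim\|\nabla(u-v)\|+t\|\nabla^2v\|\lesssim t^{-1}\|u-v\|+t\|\nabla^2v\|+t\|\LL u\| .
\]
Taking the infimum over $v$ gives, for some $a\in(0,1]$,
\[
a\,\Phi(t)\le\KK(t,u)^2+t^2\|\LL u\|^2=t\Phi'(t)+t^2\|\LL u\|^2 .
\]
Thus $(t^{-a}\Phi)'\ge-t^{1-a}\|\LL u\|^2$, and also $\Phi(t)\lesssim t^{-2}\|u\|^2+t^2\|\LL u\|^2$. Integrating from $s$ to $t$, we find
\[
\KK(s,u)^2\lesssim\Phi(s)\le(s/t)^a\big(\Phi(t)+t^2\|\LL u\|^2\big),
\]
and the lemma follows.
\end{proof}

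\begin{proof}[Proof of Theorem \ref{th:A}, assuming Theorem \ref{th:quad}]
By Lemma \ref{lem:fc}, $\LL$ has a bounded $H^\infty$ calculus. Let $u\in H^2_w$. McIntosh's theorem \cite{Mc}, applied to the function $z^{-1/2}\psi(z)$, gives
\[
\|\sqrt\LL u\|^2\approx\sum_tt^{-2}\|\Psi_tu\|^2 .
\]
For $v\in H^2_w$ we have $\|\Psi_tu\|\lesssim\|u-v\|+t^2\|Lv\|$. Hence $t^{-1}\|\Psi_tu\|\lesssim\KK(t,u)$, and \eqref{Kfun} yields $\|\sqrt\LL u\|\lesssim\|\nabla u\|$.

Conversely, $u=\sum_tg_t$ in $L^2_w$, where $g_t=(\psi^2\psi_1)(t^2\LL)u$ satisfies $\|g_t\|+t^2\|\LL g_t\|\lesssim\|\Psi_tu\|$. By Lemma \ref{lem:gain},
\[
\KK(s,u)\lesssim\sum_t\mu(s/t)^{a/2}\,t^{-1}\|\Psi_tu\| .
\]
Young's inequality and \eqref{Kfun} give $\|\nabla u\|\lesssim\|\sqrt\LL u\|$. Finally, $H^2_w$ is dense in $H^1_w$, and it is a core for $\LL$ and hence for $\sqrt\LL$. This proves (i).
\end{proof}

\subsection{Off-diagonal estimates below $L^2$}

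\begin{lemma}\label{lem:room}
The operators $R_t$ and $t\nabla R_t$ are $2$-local at scale $t$. There is $q<2$, with $w\in A_q$, such that $R_t$ is also $q$-local at scale $t$.
\end{lemma}

\begin{proof}
We use Davies' conjugation. Let $\phi(y)=-\eps(1+|y-x|^2/t^2)^{1/2}$. For $u\in H^2_w$,
\[
\big|(1+t^2L)(e^\phi u)-e^\phi(1+t^2L)u\big|\lesssim\eps\big(|e^\phi u|+t|\nabla(e^\phi u)|\big).
\]
For small $\eps$ the error can be absorbed, and we get $\|e^\phi u\|+t\|e^\phi\nabla u\|\lesssim\|e^\phi(1+t^2\LL)u\|$. This extends to $D(\LL)$ by density, and proves the first assertion.

By the weighted Sobolev inequality \cite{FKS}, there is $r\in(1,2)$ such that
\[
\av{R_tf}_{r',B_t(x)}\lesssim w(B_t(x))^{-1/2}\big\|e^{-c|\cdot-x|/t}f\big\| .
\]
By duality and doubling, $\av{\widetilde R_tf}_{2,B_t(x)}\lesssim\MM_rf(x)$ for all $x$ and $t$.

Now fix $t$, and let $g=\widetilde R_tf$ with $f$ bounded and compactly supported. For $s\le t$ we have $g=\widetilde R_s\big(g+(s/t)^2(f-g)\big)$, so $\av g_{2,B_s(x)}\lesssim\MM_rg(x)+\MM_2f(x)$. For $s>t$, the $2$-locality of $\widetilde R_t$ gives $\av g_{2,B_s(x)}\lesssim\MM_2f(x)$. Therefore
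\[
\MM_2g\lesssim\MM_rg+\MM_2f .
\]
We apply Gehring's argument. The weak type inequality for the maximal operator of the doubling measure $w\,dx$, together with its reverse, gives
\[
\int_{|g|>\lambda}|g|^2w\lesssim\lambda^{2-r}\int_{|g|>c\lambda}|g|^rw+\int_{|f|>c\lambda}|f|^2w,\qquad\lambda>0 .
\]
Multiply by $\eps\lambda^{\eps-1}$ and integrate over $0<\lambda<K$. The finite quantity $X=\int|g|^2\min(|g|,K)^\eps w$ then satisfies $X\le C\eps X+C\int|f|^{2+\eps}w$. Take $\eps$ small and let $K\to\infty$. We find that $\widetilde R_t$ is uniformly bounded on $L^{2+\eps}_w$, so $R_t$ is uniformly bounded on $L_w^{(2+\eps)'}$. Interpolation with the $2$-locality shows that $R_t$ is $q$-local for all $q<2$ close to $2$.
\end{proof}

\subsection{The $T(b)$ argument for the adjoint}

\begin{lemma}\label{lem:dual}
We have $\sum_t\|\widetilde\Psi_tf\|^2\lesssim\|f\|^2$.
\end{lemma}

\begin{proof}
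Write $\|\cdot\|_\sigma$ for the norm of $L^2_\sigma$. The assertion is equivalent to $\sum_t\|\Psi_t^*g\|_\sigma^2\lesssim\|g\|_\sigma^2$. By density we may take $g$ in the domain and in the range of $\LL^*$, so that the sum is finite.

We first smooth $\Psi_t^*$ on both sides. Since $(I-P_{\eps s})R_s=\eps\vec V_{\eps s}\cdot s\nabla R_s$, we can fix $\eps$ so that $R_s^*(I-P_{\eps s})$ has norm at most $1/2$. For $v\in D(\LL^*)$, the identity $v=R_s^*(v+s^2\LL^*v)$ then gives
\[
\|v\|_\sigma\lesssim\|P_{\eps s}v\|_\sigma+s^2\|\LL^*v\|_\sigma .
\]
Take $v=\Psi_t^*g$ and $\eps s=\delta t$. The last term is then at most $C\delta^2\|(\Psi'_t)^*g\|_\sigma$. By Lemma \ref{lem:fc}(ii), it can be absorbed in the sum over $t$ once $\delta$ is small. Fix such a $\delta$. Next, the boundedness of $t\nabla\Psi_t$ and \eqref{LP} give, for every $g\in L^2_\sigma$,
\begin{equation}\label{high2}
\sum_t\|\Psi_t^*(I-P_{\delta t})g\|_\sigma^2\lesssim\sum_t\|\vec V_{\delta t}\,g\|_\sigma^2\lesssim\|g\|_\sigma^2 .
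\end{equation}
It remains to estimate the square function of $\theta_t=P_{\delta t}\Psi_t^*P_{\delta t}$. By Lemmas \ref{lem:room} and \ref{lem:local}, the kernel of $\theta_t^*$ satisfies \eqref{kernel}, and hence so does that of $\theta_t$. We apply Lemma \ref{lem:Tb} with the weight $\sigma$.

Given $Q$ and $e$, let $b=R_s^*(1_Qe)$ with $s=\eps_0\ell(Q)$. Then $\|b\|_\sigma\lesssim\sigma(Q)^{1/2}$, and
\[
\|\Psi_t^*b\|_\sigma\lesssim t^2\|\LL^*b\|_\sigma\lesssim(t/s)^2\sigma(Q)^{1/2}.
\]
With \eqref{high2}, this gives the first condition in \eqref{testing}, with a constant depending on $\eps_0$.

For the second, choose $\eta\in C_c^\infty$ supported in $Q$, with $0\le\eta\le1$, $|Q\cap\{\eta\ne1\}|\le\tau|Q|$ and $|\nabla^2\eta|\le C_\tau\ell(Q)^{-2}$. For any unit vector $e'$,
\begin{align*}
\Big|\int_Q(b-e)\cdot\overline{e'}\Big|&\le\sigma(Q)^{1/2}\|(R_s-I)(1_Qe')\|\\
&\lesssim\sigma(Q)^{1/2}\big(\|1_Q-\eta\|+s^2\|\nabla^2\eta\|\big)\lesssim(\tau^c+C_\tau\eps_0^2)|Q| .
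\end{align*}
It remains to choose first $\tau$ and then $\eps_0$ small.
\end{proof}

Since $\widetilde\Psi_t$ is $2$-local, it acts on constants. Define the matrix function $\gamma_t$ by $\gamma_te=\widetilde\Psi_te$. We record two standard consequences; compare \cite[Section 4.2]{EHH}. Splitting a constant into its parts on and off $3Q$, we get from Lemma \ref{lem:dual} that $\sum_{t\le\ell(Q)}\int_Q|\gamma_t|^2w\lesssim w(Q)$. Hence, by Carleson's lemma, for any functions $g_t$,
\begin{equation}\label{embed}
\sum_t\|\gamma_tE_tg_t\|^2\lesssim\big\|\sup_t|E_tg_t|\big\|^2 .
\end{equation}
On a dyadic cube $Q$ of side $t$ we have $\widetilde\Psi_tg-\gamma_tE_tg=\widetilde\Psi_t(g-\fint_Qg)$. Locality and the weighted Poincar\'e inequality on the cubes $2^jQ$ therefore give
\begin{equation}\label{principal}
\|\widetilde\Psi_tg-\gamma_tE_tg\|\lesssim t\|\nabla g\|,\qquad g\in H^1_w .
\end{equation}

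\subsection{The quadratic estimate for $\LL$}
The preceding proof does not apply to $\Psi_t$, because we have no analogue of \eqref{high2} for it. We argue differently.

In this subsection we index by $j\in\Z$ in place of $t=2^{-j}$. By density we may take $f$ in the domain and in the range of $\LL$. Put
\[
\Sq^2=\sum_j\|\Psi_jf\|^2<\infty,\qquad a_j=\sum_i2^{-|i-j|/2}\|\Psi_if\|,\qquad u_j=h(4^{-j}\LL)f .
\]
Then $\sum a_j^2\lesssim\Sq^2$. Also $u_j\to f$ as $j\to\infty$ and $u_j\to0$ as $j\to-\infty$, at geometric rates. By \eqref{telescope},
\begin{equation}\label{incr}
u_j-u_{j-1}=\Psi_jv_j,\qquad\text{where }\ v_j=\psi_1(4^{-j}\LL)\Psi_jf,\quad\|v_j\|\lesssim\|\Psi_jf\| .
\end{equation}
For a large integer $J$, we estimate the increments $d_j=u_{j+J}-u_j$ from below and from above.

\begin{claim}\label{cl:lower}
If $J$ is large, then $\sum_j\|d_j\|^2\ge c\,(\log J)^2\Sq^2$.
\end{claim}

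\begin{proof}[Proof of the claim]
We use Hilbert's inequality, as in the classical lower bound for triangular truncation \cite{KP}. By Lemma \ref{lem:fc}(i), $\|\Psi_j\Psi_i\|\lesssim2^{-|i-j|}$. Summing \eqref{incr} over the indices up to $i$ when $i<j$, and over those beyond $i$ when $i\ge j$, we get
\[
\|\Psi_ju_i-1_{\{i\ge j\}}\Psi_jf\|\lesssim2^{-|i-j|/2}a_j .
\]
With $g_j=\widetilde\Psi_j\Psi_jf$, it follows that
\[
\big|\langle d_i,g_j\rangle-1_{\{1\le j-i\le J\}}\|\Psi_jf\|^2\big|\lesssim\big(2^{-|i-j|/2}+2^{-|i+J-j|/2}\big)a_j^2 .
\]
Divide by $j-i$ and sum over $i\ne j$. Hilbert's inequality for sequences in a Hilbert space gives
\[
(\log J-C)\Sq^2\le\Big|\sum_{i\ne j}\frac{\langle d_i,g_j\rangle}{j-i}\Big|\le\pi\Big(\sum_i\|d_i\|^2\Big)^{1/2}\Big(\sum_j\|g_j\|^2\Big)^{1/2}.
\]
The last factor is at most $C\Sq$, and the claim follows.
\end{proof}

\begin{claim}\label{cl:upper}
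We have $\sum_j\|d_j\|^2\le J\|f\|^2+C_J\Sq\|f\|+C\Sq^2$, with $C$ independent of $J$.
\end{claim}

\begin{proof}[Proof of the claim]
Sum the identity $\|d_j\|^2=\|u_{j+J}\|^2-\|u_j\|^2-2\RE\langle d_j,u_j\rangle$ over $j$. Using \eqref{incr}, we obtain
\begin{equation}\label{energy}
\sum_j\|d_j\|^2=J\|f\|^2-2\RE\sum_{r=1}^J\sum_j\langle v_{j+r},\widetilde\Psi_{j+r}u_j\rangle .
\end{equation}
Since $\|\nabla\Psi_i\|\lesssim2^i$, we have $2^{-j}\|\nabla u_j\|\lesssim\sum_{i\le j}2^{i-j}\|\Psi_if\|\le a_j$. So \eqref{principal} gives
\[
\|\widetilde\Psi_{j+r}u_j\|\le\|\gamma_{j+r}E_{j+r}u_j\|+C2^{-r}a_j .
\]
The last terms contribute at most $C\Sq^2$ to \eqref{energy}.

The operator $h(t^2\LL)$ is a polynomial in $R_t$. It is therefore $q$-local, with $q<2$ from Lemma \ref{lem:room}, and Lemma \ref{lem:local}(i) gives $|E_{j+r}u_j|\le C_r\MM_qf$ for all $j$. By \eqref{embed},
\[
\sum_j\|\gamma_{j+r}E_{j+r}u_j\|^2\le C_r\|\MM_qf\|^2\le C_r\|f\|^2 .
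\]
These terms contribute at most $C_J\Sq\|f\|$ to \eqref{energy}.
\end{proof}

Fix $J$ so large that Claim \ref{cl:lower} holds and $c(\log J)^2\ge C+1$, with $C$ from Claim \ref{cl:upper}. Then $\Sq^2\le J\|f\|^2+C_J\Sq\|f\|$, so $\Sq\lesssim\|f\|$. With Lemma \ref{lem:dual}, this proves Theorem \ref{th:quad}, and hence Theorem \ref{th:A}. \qed

\section{The Kato problem in $L^p_w$}\label{s4}

This section proves Theorem \ref{th:B}. Its hypothesis is self-dual: the operator $L^*=\DD_k^*A^*\DD_l$ satisfies \eqref{hyp} with $(k,l,p,w)$ replaced by $(l,k,p',\sigma)$. For $\zeta\notin\Sigma_\vartheta$, put
\[
S_\zeta=\DD_k(L-\zeta)^{-1}\DD_l^*,\qquad t(\zeta)=(1+|\zeta|)^{-1/m}.
\]
By \eqref{hyp}, $(L-\zeta)^{-1}$ has norm $O(t(\zeta)^m)$ on $H^{-l}$. Conjugation with $L$ gives the same bound on $H^k$. Interpolating these two bounds with \eqref{hyp}, we get
\begin{equation}\label{interp}
\|(L-\zeta)^{-1}\|_{H^a\to H^b}\lesssim t(\zeta)^{m-(b-a)},\qquad-l\le a\le b\le k .
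\end{equation}
Lemma \ref{lem:std}(iii), applied to $\Lambda^{-l}L\Lambda^{-k}$ and to its inverse, gives
\begin{equation}\label{MZ}
\tn{Lu_i}_{-l}\approx\tn{u_i}_k\approx\tn{\DD_ku_i}.
\end{equation}

\subsection{Off-diagonal estimates below $L^p$}

\begin{lemma}\label{lem:Slocal}
There is $q<p$, with $w\in A_q$, such that $S_\zeta$ is $q$-local at scale $t(\zeta)$, uniformly in $\zeta\notin\Sigma_\vartheta$.
\end{lemma}

\begin{proof}
Let $t=t(\zeta)$. Dilation by $t$ preserves $[w]_{A_p}$, and turns $t^m(L-\zeta)$ into $T=\DD_l^*A'\DD_k$, where
\[
A'_{\beta\alpha}(x)=t^{m-\av\alpha-\av\beta}A_{\beta\alpha}(t\cdot x)-t^m\zeta\,1_{\{\alpha=\beta=0\}}I
\]
is uniformly bounded. The $(\alpha,\beta)$ entry of $S=\DD_kT^{-1}\DD_l^*$ is the dilate of the corresponding entry of $S_\zeta$, multiplied by $t^{\av\alpha+\av\beta-m}\ge1$. So it suffices to show that $S$ is $q$-local at scale $1$. We keep the name $w$ for the dilated weight.

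By \eqref{interp}, $S$ is uniformly bounded on $L^p_w$. Hence $\Lambda^{-l}T\Lambda^{-k}$ is invertible on $L^p_w$, with uniform bounds. It is bounded on $L^q_w$ for all $q$ near $p$. By Sneiberg's theorem \cite{Sn}, in the quantitative form of \cite[Appendix A]{ABES}, it remains uniformly invertible for some $q<p$, and the two inverses agree on $L^p_w\cap L^q_w$.

Let $F\in L^p_w$ have compact support, and put $u=T^{-1}\DD_l^*F\in H^{k,q}_w$. Let $\phi(y)=-\eps(1+|y-x|^2)^{1/2}$. By the Leibniz rule,
\[
e^\phi\DD_k=U\DD_ke^\phi,\qquad e^\phi\DD_l^*=\DD_l^*U'e^\phi ,
\]
where the matrix functions $U,U'$ are $I+O(\eps)$. Therefore
\[
T(e^\phi u)=\DD_l^*\big(U'e^\phi F+(A'-U'A'U)\DD_k(e^\phi u)\big).
\]
For small $\eps$ the last term can be absorbed, and $\|e^\phi SF\|_{L^q_w}\lesssim\|e^\phi F\|_{L^q_w}$. Since $|y-x|\ge\rho(y-x)$ when $\rho(y-x)\ge1$, this is the required estimate.
\end{proof}

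\subsection{$R$-boundedness of the resolvent}

\begin{theorem}\label{th:R}
For all finite sequences $\zeta_i\notin\Sigma_\vartheta$ and $f_i\in H^{-l}$,
\[
\tn{(L-\zeta_i)^{-1}f_i}_k\lesssim\tn{f_i}_{-l}.
\]
\end{theorem}

\begin{proof}
The assertions for $L$ and $L^*$ are dual to one another, so we may assume $p\le2$. Write $f_i=\DD_l^*F_i$ with $\tn{F_i}\lesssim\tn{f_i}_{-l}$. Put $u_i=(L-\zeta_i)^{-1}f_i$ and $t_i=t(\zeta_i)$. By \eqref{MZ},
\begin{equation}\label{R1}
\tn{u_i}_k\lesssim\tn{f_i}_{-l}+\tn{\Lambda^{-l}\zeta_iu_i}.
\end{equation}
We split the last term into low and high frequencies. Since $\zeta_iu_i=\DD_l^*(AS_{\zeta_i}-I)F_i$,
\[
\Lambda^{-l}\zeta_iu_i=\Lambda^{-l}\DD_l^*\,P_{\delta t_i}(AS_{\zeta_i}-I)F_i+\delta^m\,\zeta_it_i^m\,V_{\delta t_i}\Lambda^ku_i .
\]
By Lemmas \ref{lem:Slocal} and \ref{lem:local}(i), $|P_{\delta t_i}(AS_{\zeta_i}-I)F_i|\le C_\delta\MM_qF_i$. Here $q<p\le2$, so the Fefferman--Stein inequality applies. In the second term, $|\zeta_i|t_i^m\le1$ and the family $V_t$ is $\ell^2$-bounded. Thus
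\[
\tn{\Lambda^{-l}\zeta_iu_i}\le C_\delta\tn{F_i}+C\delta^m\tn{u_i}_k ,
\]
with $C$ independent of $\delta$. Insert this in \eqref{R1} and take $\delta$ small.
\end{proof}

It follows that the family $\zeta(\zeta-L)^{-1}=I-L(L-\zeta)^{-1}$ is $\ell^2$-bounded on $H^{-l}$, and by \eqref{MZ} also on $H^k$. So Lemma \ref{lem:fc} is available in both spaces, with $\Psi_t=\psi(t^mL)$.

\subsection{Reduction to a smooth square function}
It remains to prove the following estimate.

\begin{theorem}\label{th:quadp}
We have $\tn{\Psi_tu}_k\lesssim\|u\|_{H^k}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:B}, assuming Theorem \ref{th:quadp}]
By \eqref{MZ}, the quadratic estimate for $L$ also holds in $H^{-l}$. Theorem \ref{th:quadp}, applied to $L^*$, gives the quadratic estimate for the adjoint in $H^{l,p'}_\sigma$, which is the dual of $H^{-l}$. Now Lemma \ref{lem:fc}(iii) gives (i).

In particular $L$ has bounded imaginary powers. So for $0<a<1$ the domain of $L^a$ is $[H^{-l},H^k]_a=H^{am-l}$, with equivalent norms \cite[Theorem 6.6.9]{Ha}. This and the law of exponents give (ii). Part (iii) follows from Theorem \ref{th:R} and the theorem of Weis \cite{We}.
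\end{proof}

We turn to Theorem \ref{th:quadp}. By density we may assume that $Lu\in H^k$, so that its left side is finite. The terms with $t>1$ are harmless, since $\Psi_t=t^{-m}\Psi_t'L^{-1}$. \emph{From now on, $t\le1$.} By partial fractions, $\Psi_tL^{-1}=\sum_{j=1}^3c_j(L+jt^{-m})^{-1}$. Hence
\[
K_t:=A\,\DD_k\Psi_tL^{-1}\DD_l^*A=\sum_{j=1}^3c_j\,A\,S_{-jt^{-m}}A
\]
is uniformly bounded and $q$-local at scale $t$. It satisfies $K_t\DD_ku=A\DD_k\Psi_tu$.

\begin{lemma}\label{lem:smooth}
If $\delta$ is small enough, then for $u$ as above and all $v\in H^k$,
\begin{align}
\tn{\Psi_tu}_k&\lesssim\tn{P_{\delta t}K_t\DD_ku}+\|u\|_{H^k},\label{left}\\
\tn{K_t(I-P_{\delta t})\DD_kv}&\lesssim\|v\|_{H^k}.\label{right}
\end{align}
\end{lemma}

\begin{proof}
Since $L\Psi_tu=\DD_l^*K_t\DD_ku$, we have
\[
\Lambda^{-l}L\Psi_tu=\Lambda^{-l}\DD_l^*\,P_{\delta t}K_t\DD_ku+\delta^mV_{\delta t}\Lambda^k\Psi'_tu .
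\]
By \eqref{MZ}, $\tn{\Psi_tu}_k\le C\tn{P_{\delta t}K_t\DD_ku}+C\delta^m\tn{\Psi_t'u}_k$. By Lemma \ref{lem:fc}(ii), $\tn{\Psi'_tu}_k\lesssim\tn{\Psi_tu}_k+\|u\|_{H^k}$, where the last term accounts for $t>1$. This gives \eqref{left} for small $\delta$.

For \eqref{right}, we use \eqref{MZ}, Lemma \ref{lem:fc}(i) and \eqref{LP} in turn:
\[
\tn{\Psi_t(I-P_{\delta t})v}_k\lesssim\tn{\Psi'_t\,t^{-m}(I-P_{\delta t})v}_{-l}\lesssim\tn{V_{\delta t}\Lambda^kv}\lesssim\|v\|_{H^k}.\qedhere
\]
\end{proof}

Fix such a $\delta$, and put $\theta_t=P_{\delta t}K_tP_{\delta t}$. By Lemma \ref{lem:smooth}, Theorem \ref{th:quadp} follows from the bound $\tn{\theta_tF}\lesssim\|F\|_{L^p_w}$. The kernel of $\theta_t$ satisfies \eqref{kernel}, so by Lemma \ref{lem:Tb} we only need test functions.

\subsection{The $T(b)$ argument}
Our test functions are modeled on those of \cite{AKMc}. Let $Q$ be a dyadic cube of side $\ell\le1$, and let $e$ be a unit vector. Let $\chi$ be a smooth cutoff that equals $1$ on $Q$, is supported in a ball of radius $2\ell$, and satisfies $|D^\alpha\chi|\le C_\alpha\ell^{-\av\alpha}$. For a small $\eps$, set
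\[
\lambda=(\eps\ell)^{-m},\qquad v=(L+\lambda)^{-1}\DD_l^*(A\chi e),\qquad b=\chi e-\DD_kv .
\]
By \eqref{interp}, with constants independent of $\eps$,
\begin{equation}\label{vbound}
\|b\|_{L^p_w}+\|v\|_{H^k}+\lambda\|v\|_{H^{-l}}\lesssim w(Q)^{1/p}.
\end{equation}

\begin{lemma}
If $\eps$ is small enough, then $b$ satisfies \eqref{testing}.
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty$ supported in $Q$, with $0\le\eta\le1$, $|Q\cap\{\eta\ne1\}|\le\tau|Q|$ and $|\DD_m\eta|\le C_\tau\ell^{-m}$. Integrating by parts and using \eqref{vbound}, we get
\[
\Big|\int\eta\,\DD_kv\Big|\lesssim\|v\|_{H^{-l}}\|\DD_m\eta\|_{L^{p'}_\sigma}\le C_\tau\eps^m\,w(Q)^{1/p}\sigma(Q)^{1/p'}\le C_\tau\eps^m|Q| .
\]
By Lemma \ref{lem:std}(i) and H\"older's inequality, $\int_Q(1-\eta)|\DD_kv|\lesssim\tau^{1/r'}|Q|$. Choosing first $\tau$ and then $\eps$ small gives $|\fint_Qb-e|\le1/4$. We fix this $\eps$.

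By construction, $\DD_l^*Ab=(L+\lambda)v-Lv=\lambda v$. Thus $K_tb=\lambda A\DD_k\Psi_tL^{-1}v$. Since $\Psi_tL^{-1}$ has norm $O(t^m)$ on $H^k$,
\[
\|K_tb\|_{L^p_w}\lesssim(t/\ell)^mw(Q)^{1/p}.
\]
The function $(I-P_{\delta t})\chi=(\delta t)^mV_{\delta t}\Lambda^m\chi$ obeys the same bound. Now write
\[
K_tP_{\delta t}b=K_tb-K_t(I-P_{\delta t})(\chi e)+K_t(I-P_{\delta t})\DD_kv .
\]
The first two terms are summable in norm over $t\le\ell$. The third is controlled by \eqref{right} and \eqref{vbound}. Since the family $P_t$ is $\ell^2$-bounded, $\tn{(\theta_tb)_{t\le\ell}}\lesssim w(Q)^{1/p}$.
\end{proof}

This completes the proof of Theorem \ref{th:quadp}, and hence of Theorem \ref{th:B}. \qed

\section{Applications and sharpness}\label{s5}

In this section we prove Theorem \ref{th:C}. Norms are those of unweighted $L^2$.

\begin{proof}[Proof of {\rm(a)}]
For $\lambda>0$, Plancherel's theorem gives $\|(L+\Delta)u\|\le\gamma\|\nabla^2u\|\le\gamma\|(\lambda-\Delta)u\|$. So $\lambda+L:H^2\to L^2$ is invertible, and
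\begin{equation}\label{W22}
\lambda\|u\|+\|\nabla^2u\|\lesssim\|(\lambda+L)u\| .
\end{equation}
Thus $L$ is closed and sectorial. Letting $\lambda\to0$ gives $\|\nabla u\|^2\le\|u\|\,\|\nabla^2u\|\lesssim\|u\|\,\|Lu\|$, and Theorem \ref{th:A} applies.

In the parabolic case we also have $\|\nabla_x^2u\|\le\|(\lambda+\partial_\tau-\Delta)u\|$. Hence $1+\partial_\tau+L$ satisfies \eqref{hyp}, with weights $\kappa=(1,\dots,1,2)$, $k=2$ and $l=0$. Theorem \ref{th:B} and parabolic scaling give
\[
\|\sqrt{\lambda+\partial_\tau+L}\,u\|\approx\sqrt\lambda\,\|u\|+\|\nabla_xu\|+\||\partial_\tau|^{1/2}u\| ,
\]
uniformly in $\lambda>0$. For sectorial $T$, the difference $\sqrt{\lambda+T}-\sqrt T$ has norm $O(\sqrt\lambda)$. So we may let $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Let $g$ be a periodic $C^{1,1}$ function on the line with $g''=\pm1$ almost everywhere. Put $s_j=g''(x_j)$ and
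\[
u(x)=e^{-\eps\sqrt{1+|x|^2}}\big(g(x_1)+i\,g(x_2)\big).
\]
Then
\[
\nabla^2u=e^{-\eps\sqrt{1+|x|^2}}\big(\operatorname{diag}(s_1,is_2,0,\dots,0)+O(\eps)\big).
\]
For small $\eps$ we may therefore define
\[
A=I+(\eps u-\Delta u)\,\frac{\overline{\nabla^2u}}{|\nabla^2u|^2}
=\operatorname{diag}\Big(\frac{1-is_1s_2}2,\frac{1+is_1s_2}2,1,\dots,1\Big)+O(\eps).
\]
The first expression shows that $Lu=-\eps u$. The second shows that $|A-I|\le1+C\eps$ and $\RE A\xi\cdot\bar\xi\ge(\frac12-C\eps)|\xi|^2$. The function $u$ and its derivatives up to order two are bounded and decay exponentially. So $u\in H^{2,p}_w$ for every $p$ and every $w\in A_p$.
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
As in (a), it suffices to prove the classical estimate \eqref{W22}, since invertibility then follows by the method of continuity. We recall the argument. With $a=\tr A/|A|^2$ we have $|aA-I|^2=1-2\det A/|A|^2\le1-c$. Hence $\|\nabla^2u\|\lesssim\|Lu\|$. By scaling, it remains to bound $\|u\|$ by $\|f\|$, where $u\in H^2$ is real and $f=(1+L)u$.

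Let $C_0=2\sup\tr A$. The function $(|x-x_0|^2+C_0)/R^2$ is a supersolution of $1+L$, and it is at least $1$ on $\partial B_R(x_0)$. Since $n=2$, the Aleksandrov maximum principle \cite[Theorem 9.1]{GT} gives
\[
|u(x_0)|\le C_0R^{-2}\sup_{B_R(x_0)}|u|+CR\,\|f\|_{L^2(B_R(x_0))}.
\]
Let $X=\sum_Q\sup_Q|u|^2$, the sum being over a grid of squares of side $R$. It is finite by Sobolev embedding, and $X\le CR^{-4}X+C_R\|f\|^2$. Taking $R$ large gives $\|u\|\lesssim\|f\|$.
\end{proof}

\end{document}
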